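# Learning from uncertain labels: efficient estimation in sparse block models in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a stochastic block model with bounded average degree, a positive fraction of the labels cannot be recovered. Inference on the edge probabilities therefore rests on the marginal likelihood, a sum over exponentially many labellings. We show that this computational obstacle costs nothing in asymptotic precision. For the symmetric two-community model we construct a polynomial-time estimator that is asymptotically normal and attains the information bound at every parameter above the Kesten–Stigum threshold. Below that threshold no consistent estimator exists.

The estimator combines weak recovery, moment estimates, and one Newton step on a belief propagation equation. Two results make it work. First, the linearized belief propagation recursion is stable throughout the supercritical region. Second, a small set of held-out edges can be turned into side information that behaves as if it were independent of the graph.

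## 1 Introduction

Large networks are usually sparse: each vertex has only a few neighbours. When such a network is described by a stochastic block model, there are two things to learn: 1) the few parameters that govern the edge probabilities; and 2) the many latent labels. The empirical Bayes approach to the first task is to integrate out the labels and maximize the marginal likelihood. We ask whether a feasible procedure can extract all the information in this likelihood.

For growing degrees the answer is known. Celisse et al. (2012) prove consistency of maximum likelihood and variational estimators in dense graphs. Bickel et al. (2013) show that both are asymptotically normal and efficient when the average degree grows faster than $\log n$, and Tang et al. (2022) obtain efficiency results for spectral estimators. In these regimes the labels can be recovered exactly, so the model behaves as if they were observed.

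At bounded degree much less is available. Mossel et al. (2015) estimate the parameters consistently from cycle counts above the Kesten–Stigum threshold, and show that this is impossible below it. The non-backtracking spectrum also gives consistent estimates (Bordenave et al., 2018), with error bounds of the form $n^{-c}$ (Stephan and Massoulié, 2022). Ghandali (2026) relates the threshold to the Fisher information in short cycles. Decelle et al. (2011) propose, on non-rigorous grounds, to maximize the marginal likelihood by an EM algorithm whose E-step is belief propagation (BP). We know of no published estimator for this regime that runs in polynomial time and has been proved efficient.

The difficulty is one of scale. Suitably initialized, BP labels the vertices with optimal accuracy (Mossel et al., 2016; Yu and Polyanskiy, 2024). An error of $o(1)$ per vertex, however, only determines the score up to $o(n)$. Efficiency requires $o(\sqrt n)$.

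We reach this precision for two symmetric communities, all the way to the threshold. Section 2 gives the setting and a formula for the information. Section 3 presents the estimator and the main theorem, and Section 4 states the two propositions behind it. All proofs are in the Appendix.

## 2 Marginal likelihood and belief propagation

### 2.1 Setting

The labels $\sigma_1,\dots,\sigma_n$ are independent and uniform on $\{-1,1\}$. Given the labels, each pair $\{i,j\}$ is an edge independently with probability $d(1+\lambda\sigma_i\sigma_j)/n$. Only the graph $G$ is observed. We write $|G|$ for its number of edges and $p_\theta(G)$ for its marginal likelihood at $\theta=(d,\lambda)$. The supercritical region is
$$\Theta=\{(d,\lambda):\ |\lambda|<1,\ s:=d\lambda^2>1\}.$$
Both signs of $\lambda$ are allowed.

### 2.2 The recursion on a tree

Let $x\oplus y=(x+y)/(1+xy)$; an empty $\oplus$-sum is $0$. Consider a Galton–Watson tree with Poisson($d$) offspring. The root has a uniform label, and each child has its parent's label times an independent sign of mean $\lambda$. *Ideal hints* of strength $\kappa\in(0,1]$ are the variables $Y_v=\sigma_v\epsilon_v$, where the $\epsilon_v$ are independent signs of mean $\kappa$, independent of everything else.

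Let $X_k$ be the conditional mean of the root label given the tree and the hints at depth $k$. Its law is symmetric, and Bayes' rule gives
$$E\varphi(X_{k+1})=E[Z\,\varphi(z_1\oplus\dots\oplus z_D)],\qquad Z=\tfrac12\prod_i(1+z_i)+\tfrac12\prod_i(1-z_i).\tag{1}$$
Here $D\sim\text{Poisson}(d)$ and the $z_i$ are independent copies of $\lambda X_k$.

**Fact 1** (Yu and Polyanskiy, 2024, Theorem 1). Recursion (1) has at most one symmetric fixed point on $[-1,1]$ other than $\delta_0$. From any symmetric law other than $\delta_0$, the iterates converge weakly to this fixed point if it exists, and to $\delta_0$ otherwise.

For $\theta\in\Theta$ the fixed point exists, as inequality (6) below shows. We denote it by $\mu_\theta$ and let $X\sim\mu_\theta$. For odd functions $b$, put
$$(Lb)(z)=d\lambda\,E\Big[\frac{1-X^2}{1+\lambda zX}\,b(X\oplus\lambda z)\Big],\qquad b_*(z)=E\Big[\frac{zX^2}{1+\lambda zX}\Big].\tag{2}$$
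The information per vertex will be $J(\theta)=\operatorname{diag}\big(1/(2d),\,I(\theta)\big)$, where
$$I(\theta)=\frac d2\,E[Xb_*(X)]+d\sum_{j\ge1}E[X\,(L^jb_*)(X)].\tag{3}$$

### 2.3 Weak recovery

Labels correlated with the truth can be found throughout $\Theta$ (Massoulié, 2014; Mossel et al., 2018). We use the following form of this result.

**Fact 2** (Mossel et al., 2018, Section 2). For every $s_0>1$ there is $c>0$ such that the following holds along any bounded parameter sequence with $d\lambda^2\ge s_0$. A polynomial-time algorithm, given $G$ and the parameters, returns $\hat\sigma\in\{-1,1\}^n$ with $|\hat\sigma\cdot\sigma|\ge cn$, with probability tending to one.

In Appendix A.5 we turn this into a polynomial-time *recovery routine* that needs no parameters. It returns $\tau\in[-1,1]^n$ with $\sum_v\tau_v=0$ and, with probability tending to one, $|\tau\cdot\sigma|\ge c'n$.

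## 3 An efficient one-step estimator

### 3.1 Construction

The estimator has two tuning parameters: a small $\varepsilon>0$ and an integer $r\ge1$. Put $\kappa=\varepsilon^2$.

1) **Split.** Orient each edge at random. Independently assign it to $G_0$ with probability $1-\varepsilon$, and to each of $H_1,H_2,H_3$ with probability $\varepsilon/3$. Run the recovery routine on $G_0$ to obtain $\tau$.

2) **Make hints.** Let $R_v^{(l)}=\tau_u$, where $v\to u$ is a uniformly chosen edge of $H_l$ leaving $v$. If there is none, let $R_v^{(l)}=0$. Put $\hat\gamma=(n^{-1}\sum_vR_v^{(2)}R_v^{(3)})^{1/2}$. Draw independent signs $Y_v$ with means $\kappa R_v^{(1)}/\hat\gamma$.

3) **Match moments.** Put $\hat d=2|G|/n$ and $\tilde\lambda=(\kappa^2|G_0|)^{-1}\sum_{ij\in G_0}Y_iY_j$.

4) **Propagate.** On $G_0$, ignoring orientations, define as functions of $\ell$
$$x^0_{i\to j}=\kappa Y_i,\qquad x^{k+1}_{i\to j}=\bigoplus_{u\sim i,\ u\ne j}\ell\,x^k_{u\to i},\qquad U_r(\ell)=\sum_{ij\in G_0}\frac{x^r_{i\to j}x^r_{j\to i}}{1+\ell\,x^r_{i\to j}x^r_{j\to i}}.\tag{4}$$

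5) **Update.** Put $\hat I=-U_r'(\tilde\lambda)/n$ and $\hat\lambda=\tilde\lambda+U_r(\tilde\lambda)/(n\hat I)$.

If a step is undefined or $|\tilde\lambda|\ge1$, set $\hat\lambda=0$ and $\hat I=1$. The derivative $U_r'$ includes the dependence of the messages on $\ell$. Apart from the recovery routine, the procedure takes $O(r(n+|G|))$ arithmetic operations.

Several ingredients are borrowed. The equation $U_r=0$ is a finite-depth form of the EM equation of Decelle et al. (2011). Running BP after weak recovery is due to Mossel et al. (2016), and edge splitting is used for label recovery by Abbe et al. (2016). Step 5 is Le Cam's one-step device.

### 3.2 Main result

Write $\hat\theta=(\hat d,\hat\lambda)$. Part (a) below supplies the benchmark, and part (b) shows that $\hat\theta$ attains it.

**Theorem.** *The function $I$ is continuous and positive on $\Theta$. There are functions $\Delta_n(\theta)\in\mathbb R^2$ of the graph with the following properties.*

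*(a) If $\theta_n\to\theta\in\Theta$ and $h\in\mathbb R^2$, then under $\theta_n$*
$$\log\frac{p_{\theta_n+h/\sqrt n}}{p_{\theta_n}}=h^T\Delta_n(\theta_n)-\tfrac12h^TJ(\theta)h+o_P(1),\qquad \Delta_n(\theta_n)\Rightarrow N(0,J(\theta)).$$

*(b) For every compact $K\subset\Theta$ and every $\delta>0$ there are $\varepsilon$ and $r$ such that*
$$\limsup_{n\to\infty}\ \sup_{\theta\in K}P_\theta\Big(\big\|\sqrt n(\hat\theta-\theta)-J(\theta)^{-1}\Delta_n(\theta)\big\|+|\hat I-I(\theta)|>\delta\Big)\le\delta .$$

*Proof:* See Appendix A.6.

**Corollary.** *There are sequences $\varepsilon_n$ and $r_n=O(\log n)$, not depending on $\theta$, for which the polynomial-time estimator $\hat\theta$ satisfies*
$$\sqrt n(\hat\theta-\theta)\Rightarrow N\big(0,\operatorname{diag}(2d,\,1/I(\theta))\big),$$
*locally uniformly on $\Theta$. It is locally asymptotically minimax among all estimators, for every bounded, continuous, bowl-shaped loss. The interval $\hat\lambda\pm z_{1-\alpha/2}(n\hat I)^{-1/2}$ has asymptotic coverage $1-\alpha$.*

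*Proof:* Take increasing compact sets $K_j$ whose interiors cover $\Theta$. For $n_j\le n<n_{j+1}$, use the constants that (b) provides for $K_j$ and $\delta=1/j$, with $n_j$ increasing fast enough. Optimality follows from (a) and the Hájek–Le Cam theorem (Van der Vaart and Wellner, 1996, Theorem 3.11.5). ∎

## 4 Why the starting values do not matter

Fix a compact $K\subset\Theta$ and a hint strength $\kappa\in(0,1]$. All statements below are uniform in $\theta\in K$.

### 4.1 Setting 1: the tree

Choose $\varrho$ with $1<\varrho<1/\max_K|\lambda|$. Let $\mathcal H$ be the space of bounded holomorphic functions on $\{|z|<\varrho\}$, with the supremum norm. The operator $L$ acts on the odd functions in $\mathcal H$. On even functions with $a(0)=0$, define
$$(Aa)(z)=d\,E[(1+\lambda zX)\,a(X\oplus\lambda z)-a(X)].$$
The operator $A$ propagates a small change in the information carried by the messages, whereas $L$ propagates a small miscalibration. Let $A_k$, $L_k$ and $b_k$ denote $A$, $L$ and $b_*$ with $X_k$ in place of $X$.

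**Proposition 1.** *The law of $X_k$ tends to $\mu_\theta$, and $A_k,L_k,b_k$ tend in norm to $A,L,b_*$. There are $C<\infty$ and $\rho<1$ such that*
$$\|A_{j+1}\cdots A_k\|+\|L_{j+1}\cdots L_k\|\le C\rho^{k-j},\qquad0\le j<k.\tag{5}$$
*Moreover, $I$ is continuous and $I\ge\frac d2(1-1/s)^2$.*

*Proof:* See Appendices A.1 and A.2.

Abbe et al. (2021) obtain a contraction through the Bhattacharyya coefficient when $s$ exceeds about $3.5$. The contraction of Yu and Polyanskiy (2024) holds for all $s>1$, but it is not multiplicative and concerns calibrated messages. We need a geometric rate for both operators.

### 4.2 Setting 2: a graph with ideal hints

Until the last step of the proof we work in the *Poisson model*. Given the labels, each ordered pair $e=(i,j)$, loops included, independently carries a Poisson number $N_e$ of edges. Its mean is $\pi_e=d(1+\lambda\sigma_e)/(2n)$, where $\sigma_e=\sigma_i\sigma_j$. Put $g(m)=m/(1+\lambda m)$ and $M=\sum_v\sigma_v$. The marginal score for $\lambda$ is
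$$W=E[S\mid G],\qquad S=\sum_e(N_e-\pi_e)g(\sigma_e)=\sum_{e\in G}g(\sigma_e)-\frac{dM^2}{2n}.$$
In particular $\|W\|_2\le\|S\|_2=O(\sqrt n)$.

Let $U_{r,\kappa}(\ell)$ be the statistic (4), computed on the whole graph from ideal hints of strength $\kappa$. Loops are dropped and parallel edges merged in this computation. We omit the argument when $\ell=\lambda$. Thus $U_{r,1}$ starts from the true labels. For a sequence of random variables $\xi_n$, write
$$\|\xi\|_*=\limsup_{n\to\infty}\ \sup_{\theta\in K}\ \|\xi_n\|_2/\sqrt n .$$

**Proposition 2.**

*(i) We have $\sup_r\|U_{r,1}\|_*<\infty$, and $\|U_{r,\kappa}-U_{r',1}\|_*\to0$ as $r,r'\to\infty$.*

*(ii) For fixed $r$, $-U'_{r,\kappa}/n$ tends in probability to a constant $I_{r,\kappa}(\theta)$. As $r\to\infty$, $I_{r,\kappa}\to I$.*

*(iii) For fixed $r\ge1$, $\|E[U_{r,1}\mid G]-W\|_2=O(1)$.*

*Proof:* See Appendix A.4.

Part (i) says that arbitrarily weak hints are as good as the true labels, at the scale $\sqrt n$. Step 2 of the estimator is designed to make the law of its hints contiguous to that of ideal hints, with constants that do not depend on $r$.

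## 5 Discussion and extensions

We showed that in the symmetric two-community model, the full information in the marginal likelihood is available in polynomial time throughout the supercritical region.

The result is asymptotic. We give no explicit rate for $\varepsilon_n$ and $r_n$, and we make no claim about EM–BP from a random start. The recovery routine in Appendix A.5 was chosen for its short justification, not for speed. Any faster routine with the same guarantee may replace it.

With more communities, BP started from weak hints and from the true labels can reach different fixed points. Proposition 2(i) should then not be expected to hold. Whether polynomial-time estimators must lose efficiency in that case is not decided here.

## APPENDIX

Throughout, $\omega(x)=\sqrt{1-x^2}$. We use Mecke's formula in the following form: an expected sum over the children of a vertex equals $d$ times the expectation for one extra, independently added child.

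### A.1 Two lemmas

**Lemma 1.** *For $X\sim\mu_\theta$ we have $s\,E\omega(X)^2<1$ and $s\,E\omega(X)\le1/|\lambda|$.*

*Proof.* Let $q_k=EX_k^2$. Let $T$ be $\lambda$ times the ordinary sum of the depth-$k$ messages of the root's children. Given the root label $\sigma$, the variable $T$ is compound Poisson with mean $\sigma sq_k$ and variance $sq_k$. Since $E[X_{k+1}T]=E[\sigma T]$, the Cauchy–Schwarz inequality gives
$$q_{k+1}\ge\frac{sq_k}{1+sq_k}.\tag{6}$$
Hence $q_k$ stays away from zero when $s>1$. At the fixed point the inequality is strict, because $T$ is unbounded and $X$ is bounded. This gives the first claim.

For the second claim, let $0\le x\le y<1$ with $y>0$, and put $t=\omega(y)$. Let $\xi$ take the values $|x\oplus(\pm y)|$ with probabilities $(1\pm xy)/2$. Then
$$E\xi=y,\qquad E\xi^2=y^2+\frac{x^2t^4}{1-x^2y^2},\qquad E\xi^3\ge\frac{(E\xi^2)^2}{E\xi}\ge y^3+2x^3t^4 .$$
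Since $x(1+\omega(x))\le3\sqrt3/4<4/3$, we have $1-\omega(x)\ge\frac34x^3$. Also $y^3\ge1-\frac32t^2+\frac38t^4$ and $t\le\frac34t^2+\frac13$. Therefore
$$E\xi^3-y^3\omega(x)-x^3\omega(y)\ \ge\ x^3\big(2t^4+\tfrac34y^3-t\big)\ \ge\ x^3\big(\tfrac{73}{32}t^4-\tfrac{15}8t^2+\tfrac5{12}\big)\ \ge\ 0,$$
as the last quadratic in $t^2$ has negative discriminant.

In (1) we have $Z\,\omega(z_1\oplus\dots\oplus z_D)=\prod_i\omega(z_i)$. Induction on $D$, averaging over the signs of the $z_i$, now gives
$$E\big[Z\,|z_1\oplus\dots\oplus z_D|^3\big]\ge E\sum_i|z_i|^3\prod_{j\ne i}\omega(z_j).$$
By Mecke's formula this reads $E|X|^3\ge d|\lambda|^3\,E|X|^3\,E\omega(X)$. ∎

Let $H^2$ be the Hardy space of the unit disc, with orthonormal basis $e_k=z^k$. For $|x|<1$ define
$$(V_xf)(z)=\frac{\omega(x)}{1+xz}\,f(x\oplus z).$$
A change of variables on the unit circle shows that $V_x$ is unitary. Also $V_xV_y=V_{x\oplus y}$.

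**Lemma 2.** *If $f=\sum_{k\text{ odd}}f_ke_k\in H^2$ has real coefficients, then with $\omega=\omega(x)$,*
$$\langle f,V_xf\rangle\le\sum_k\big(\omega+(1-\omega)(k-1)\big)f_k^2 .$$

*Proof.* We may assume $x>0$. Write $V=V_x$, and let all sums run over odd $k$. The claim is equivalent to
$$\mathcal E:=\tfrac12\|(1-V)f\|^2+(1-\omega)\sum_{k\ge3}(k-2)f_k^2\ \ge\ (1-\omega)f_1^2 .$$
For odd $k$, power series expansion gives
$$\langle V^{\pm1}e_0,e_k\rangle=\mp\omega x^k,\qquad\langle V^{\pm1}e_1,e_k\rangle=\omega x^{k-1}(k\omega^2-x^2).$$
Also $\langle Ve_0,e_0\rangle=\omega$. Take $c=(1-V)e_1-(2\omega^2/x)(1+V)e_0$. These formulas yield $\frac12\langle(1-V)f,c\rangle=\sum_k\alpha_kf_k$, where
$$\alpha_1=1+\omega,\qquad\alpha_k=-\omega x^{k-1}\big((k-2)\omega^2-x^2\big)\quad(k\ge3).$$
They also yield
$$\tfrac12(1-\omega)\|c\|^2=1-\omega^2+2\omega^3+2\omega^4=\alpha_1^2-2\omega(1+\omega)x^2 .$$
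Solving for $\alpha_1f_1$ and applying the Cauchy–Schwarz inequality, we obtain
$$(1-\omega)\alpha_1^2f_1^2\le\mathcal E\Big(\tfrac12(1-\omega)\|c\|^2+\sum_{k\ge3}\frac{\alpha_k^2}{k-2}\Big).$$
Finally,
$$\sum_{k\ge3}\frac{\alpha_k^2}{k-2}\le\omega^2x^4\sum_{j\ge0}x^{4j}\Big((2j+1)\omega^4+\frac{x^4}{2j+1}\Big)=\omega^2x^4\Big(\frac{1+x^4}{(1+x^2)^2}+x^2\operatorname{artanh}x^2\Big).$$
Since $\operatorname{artanh}x\le x/\omega$, this is at most $\omega(1+\omega)x^4$. The factor multiplying $\mathcal E$ is therefore at most $\alpha_1^2$. ∎

### A.2 Proof of Proposition 1

**Uniform convergence.** A weak limit of the laws $\mu_{\theta'}$ as $\theta'\to\theta$ is a symmetric fixed point. Its second moment is at least $1-1/s$ by Lemma 1, so it equals $\mu_\theta$. Thus $\mu_\theta$ is continuous in $\theta$.

For convex $\varphi$, the integrand in (1) is convex in each $z_i$. The recursion is therefore monotone, in the convex order, in the input law, in $d$ and in $|\lambda|$. For parameters near $\theta$, the iterates lie between those for $(d-\eta,|\lambda|-\eta)$ and $(d+\eta,|\lambda|+\eta)$. Fact 1 and continuity give convergence of all moments, uniformly on $K$.

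If $|\lambda z|<1$, then $X\oplus\lambda z$ lies in the closed unit disc. Hence $A$ and $L$ map the unit ball of $\mathcal H$ to functions that are uniformly bounded on a larger disc, so both operators are compact. Their integrands are uniformly Lipschitz in $(d,\lambda,X)$. So $A$, $L$ and $b_*$ are norm-continuous in $\theta$ and in the law of $X$.

**The spectral radius of $A$ is below one.** We use an infinitesimal form of the stringy tree lemma of Evans et al. (2000). Let $a$ be even, convex and $C^2$ on $[-1,1]$. With $y=z\oplus w$ and $c(y)=ya'(y)-a(y)$,
$$(z\partial_z+w\partial_w)\big[(1+zw)a(y)\big]=(1+zw)\,ya'(y)-2zw\,c(y).$$
The function $c$ is even and increasing in $|y|$. Hence $E[zw\,c(y)]\ge0$ for independent symmetric $z$ and $w$. This is strict if $a$ is strictly convex and neither variable is almost surely zero.

The function $z\mapsto E_w[(1+zw)a(z\oplus w)]$ is again even and convex. Induction on $D$ therefore gives, with $y=z_1\oplus\dots\oplus z_D$,
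$$E\sum_iz_i\partial_{z_i}[Za(y)]\le E[Z\,ya'(y)].$$
For strictly convex $a$, the terms with $D\ge2$ make this strict. By Mecke's formula,
$$E[X(Aa)'(X)]<E[Xa'(X)].\tag{7}$$

Direct differentiation shows that
$$(Aa)''(z)=s\,E\big[(1-X^2)^2(1+\lambda zX)^{-3}a''(X\oplus\lambda z)\big].$$
Suppose that $Aa_0=\zeta a_0$ with $a_0\ne0$ and $|\zeta|\ge1$. Let $a$ be even with $a''=|a_0''|$ on $[-1,1]$. It is strictly convex, because $a_0''$ has finitely many zeros there. The last display gives $(Aa)''\ge a''$, which contradicts (7).

**The spectral radius of $L$ is below one.** On odd functions $L=d\Lambda B$, where $\Lambda e_k=|\lambda|^{k+1}e_k$ and $B=E[\omega(X)V_X]$. By (1) and the product rules for $\omega$ and $V$,
$$B=\exp\big(d\,(E[\omega(\lambda X)V_{\lambda X}]-1)\big).$$
The exponent is self-adjoint because $X$ is symmetric. So $B$ is a positive operator on $H^2$.

Let $Lb=\zeta b$ with $\zeta\ne0$, and write $b=\sum f_ke_k$ with $\sum|f_k|^2=1$. Then
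$$\zeta\sum_k|\lambda|^{1-k}|f_k|^2=s\langle b,Bb\rangle .$$
Thus $\zeta>0$, and we may take the $f_k$ real. Put $m=\sum(k-1)f_k^2$. By Bernoulli's inequality, the sum on the left is at least $1+m(1/|\lambda|-1)$, strictly so if $m>0$.

If $m\ge1$, Lemma 1 gives $s\langle b,Bb\rangle\le sE\omega(X)\le1/|\lambda|$. If $m<1$, Lemmas 2 and 1 give
$$s\langle b,Bb\rangle\le(1-m)\,sE\omega(X)^2+m\,sE\omega(X)<1+m(1/|\lambda|-1).$$
In both cases $\zeta<1$.

**Conclusion.** By continuity and compactness of $K$, there is one integer $p$ with $\|A^p\|,\|L^p\|\le\frac14$ on $K$. From some index on, any product of $p$ consecutive factors $A_k$, or $L_k$, has norm at most $\frac12$. This proves (5). It also shows that (3) converges uniformly, so $I$ is continuous.

Let $\psi=\sum_{k\text{ odd}}|\lambda|^{(k-1)/2}E[X^{k+1}]\,e_k$. Expanding $b_*$ in powers of $z$ gives
$$E[X(L^jb_*)(X)]=\big\langle\psi,(d\Lambda^{1/2}B\Lambda^{1/2})^j\psi\big\rangle\ge0 .$$
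Hence $I\ge\frac d2\|\psi\|^2\ge\frac d2(EX^2)^2\ge\frac d2(1-1/s)^2$. ∎

### A.3 Local statistics

We generate the Poisson model from independent variables. Each vertex has a label and a hint sign. Each ordered pair $e$ has a unit-rate Poisson process, which is evaluated at $\pi_e$.

Call $\xi_v$ *local* if it is a function of the marked ball of fixed radius around $v$, bounded by a polynomial in the size of that ball. Ball sizes have bounded moments of all orders. We use two standard consequences.

- **(L1)** $E\xi_v$ differs from its value on the tree by $O(1/n)$. Vertices whose ball contains a cycle, loop or multiple edge contribute $O(1)$ in $L^2$ to $\sum_v\xi_v$. The balls around two given vertices converge to independent trees.
- **(L2)** $\|\sum_v(\xi_v-E\xi_v)\|_p=O(\sqrt n)$ for every $p<\infty$.

For (L1), a marked tree with $t\le\sqrt n$ vertices occurs with its branching-process probability times $1+O(t^2/n)$. For (L2), expose the variables vertex by vertex and apply Burkholder's inequality. Each martingale increment is bounded in $L^p$ by the effect of resampling the variables exposed at that step. The constants depend only on $K$, $p$, the radius and the polynomial.

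We also use the usual variance bound for leave-one-out sums. Let each $E_\alpha$ integrate out some subset of a family of independent variables, and suppose that $E_\alpha\zeta_\alpha=0$. Then
$$\Big\|\sum_\alpha\zeta_\alpha\Big\|_2^2\le\sum_{\alpha,\beta}\|(1-E_\beta)\zeta_\alpha\|_2^2 .\tag{8}$$
Indeed, the projections commute, so $E[\zeta_\alpha\zeta_\beta]=E[(1-E_\beta)\zeta_\alpha\cdot(1-E_\alpha)\zeta_\beta]$.

### A.4 Proof of Proposition 2

Remainders $O(\cdot)$ in this section are in $L^2$, at fixed depth.

**Step 1: influence on the tree.** For a function $\xi$ of the tree, let $\xi^{-w}$ be its value after deleting $w$ and its descendants. Put
$$\mathcal D(\xi)=E\xi^2+E\sum_{w\ne\text{root}}(\xi-\xi^{-w})^2 .$$
Given the shape of the tree, $X_k^{-w}$ is the conditional mean of the root label given fewer hints. So, with $a(z)=z^2$ and $1\le j\le k$,
$$E\sum_{\text{depth}(w)=j}(X_k-X_k^{-w})^2=E\sum_{\text{depth}(w)=j}\big(a(X_k)-a(X_k^{-w})\big)=E\big[(A_{k-j+1}\cdots A_ka)(X_{k-j})\big].$$
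The last equality is Mecke's formula, applied $j$ times along the path to $w$. By (5) this quantity is at most $C\rho^j$. Consequently $\mathcal D(f(\sigma,X_k))\le C$, uniformly in $k$ and in functions $f$ that are bounded by one and $1$-Lipschitz in $x$.

Now run the recursion on one tree with two hint strengths, obtaining $X_k^\kappa$ and $X_k^1$. Both $X_k^\kappa$ and $X^1_{k'}$, for $k'\ge k$, are conditional expectations of $X_k^1$. All their second moments tend to $EX^2$. Hence $X_k^\kappa-X_{k'}^1\to0$ in $L^2$ as $k,k'\to\infty$. It follows that, uniformly in $f$ as above,
$$\mathcal D\big(f(\sigma,X_k^\kappa)-f(\sigma,X_{k'}^1)\big)\to0 .\tag{9}$$
To see this, fix $j$. Vertices deeper than $j$ contribute at most $C\rho^j$. Each remaining term is a bounded Lipschitz function of the messages at depth $j$, and vanishes when the two sets of messages agree. So the remaining terms tend to zero.

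The same conclusions hold for $g(X_kX_k')$, where $X_k'$ comes from an independent tree and $\mathcal D$ sums over both trees.

**Step 2: a recursion for sums over vertices.** Let $x_v^0=\kappa Y_v$ and $x_v^k=\bigoplus_{u\sim v}\lambda x_{u\to v}^{k-1}$. For odd $b\in\mathcal H$ put $f(\sigma,x)=(\sigma-x)b(x)$. Let $E_v$ integrate out all variables that involve $v$, and define
$$F_k(b)=\sum_vf(\sigma_v,x_v^k),\qquad T_k(b)=\sum_v(1-E_v)f(\sigma_v,x_v^k).$$
We claim that for $k\ge1$,
$$F_k(b)=F_{k-1}(L_kb)+T_k(b)+O(1).\tag{10}$$

For a law $\nu$ on $\{-1,1\}\times[-1,1]$, let $\Psi(\nu)=Ef(\sigma_0,\bigoplus_i\lambda x_i)$. Here $\sigma_0$ is uniform and, given $\sigma_0$, the points $(\sigma_i,x_i)$ form a Poisson process of intensity $d(1+\lambda\sigma_0\sigma)\,\nu(d\sigma,dx)$. Let $\hat\nu$ be the empirical law of the pairs $(\sigma_u,x_u^{k-1})$, and let $\nu$ be the corresponding law on the tree.

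The messages entering $v$ can be computed in $G-v$ unless $v$ lies on a short cycle. That event has conditional probability $O(1/n)$. Restoring $v$ changes the empirical law by $O(1/n)$ in total variation. Hence
$$E_vf(\sigma_v,x_v^k)=\Psi(\hat\nu)+O(1/n).$$

We expand $\Psi$ around $\nu$, where it vanishes. Its first derivative there is integration against the function
$$(\sigma,x)\mapsto d\,E\big[(1+\lambda\sigma_0\sigma)\big(f(\sigma_0,X_k\oplus\lambda x)-f(\sigma_0,X_k)\big)\big]=(\sigma-x)(L_kb)(x).$$
The equality follows from $E[\sigma_0\mid X_k]=X_k$ and $E[(1-X_k^2)b(X_k)]=0$. This function has $\nu$-integral zero.

At any point between $\nu$ and $\hat\nu$, the second derivative has the form $\iint h\,d(\hat\nu-\nu)\,d(\hat\nu-\nu)$. The kernel $h$ is an expected second difference of $f$. It is bounded, and so are $\partial_xh$, $\partial_{x'}h$ and $\partial_x\partial_{x'}h$. Integration by parts bounds the double integral by a constant times
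$$\Big(\sum_\sigma|\Gamma_\sigma(1)|+\sum_\sigma\int_{-1}^1|\Gamma_\sigma(y)|\,dy\Big)^2,\qquad\Gamma_\sigma(y)=(\hat\nu-\nu)(\{\sigma\}\times[-1,y]).\tag{11}$$
This is $O(1/n)$ by (L1) and (L2) with $p=4$. Summing over $v$ proves (10).

Iterating (10) gives
$$F_r(b)=\sum_{j=0}^{r-1}T_{r-j}(L_{r-j+1}\cdots L_rb)+F_0(L_1\cdots L_rb)+O(1).\tag{12}$$
The norm $\|(1-E_w)\xi\|_2$ is at most the $L^2$ distance from $\xi$ to its value in $G-w$. So (8) and (L1) give $\|T_k(b)\|_*^2\le\sup_K\mathcal D(f(\sigma,X_k))$. The same bound applies to differences between two runs.

By (5) and Step 1, the $j$th term of (12) has norm at most $C\rho^j\|b\|$. The term $F_0$ is a sum of independent centred variables and has norm at most $C\rho^r\|b\|$.

Now compare the run $(r,\kappa)$ with the run $(r',1)$, taking $b=b_r$ and $b=b_{r'}$ respectively. For fixed $j$, the argument of the $j$th term tends to $L^jb_*$ in both runs. By (9), the difference of the two terms tends to zero. Hence $F_r(b_r)$ is bounded in $\|\cdot\|_*$, and its difference between the two runs tends to zero.

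**Step 3: proof of (i).** For $e=(i,j)$, let $h_e=g(x_i^rx_j^r)$, computed with $N_e$ set to zero. By (L1),
$$U_{r,\kappa}=\sum_e(N_e-\pi_e)h_e+\sum_e\pi_eh_e+O(1).$$
Condition on labels and hints, and apply (8) with $E_e$ integrating out $N_e$. The first sum has squared norm $\|\cdot\|_*^2$ at most $\sup_Kd\,\mathcal D(g(X_rX_r'))$, and likewise for the difference between two runs. Step 1 controls both quantities.

Up to $O(1)$, the second sum equals $\frac{dn}2\iint(1+\lambda\sigma\sigma')g(xx')\,d\hat\nu\,d\hat\nu$, where $\hat\nu$ is now the empirical law at depth $r$. We have
$$E[(1+\lambda\sigma X_r)\,g(xX_r)]=\lambda(\sigma-x)\,b_r(x).$$
Expanding around the tree law and using (11), the second sum is $d\lambda F_r(b_r)+O(1)$. Step 2 completes the proof of (i). The computation also shows that $EU_{r,\kappa}=O(1)$.

**Step 4: proof of (ii).** Let a dot denote the derivative in $\ell$ at $\lambda$, and put $m=X_rX_r'$. By (L1), (L2) and Mecke's formula, $-U_{r,\kappa}'/n$ tends in probability to
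$$I_{r,\kappa}=\frac d2\,E\frac{m^2-\dot m}{1+\lambda m}=\frac d2E[X_rb_r(X_r)]+d\lambda\,E[\dot X_rb_r(X_r)].$$
For odd $b$, the chain rule and Mecke's formula give
$$\lambda E[\dot X_kb(X_k)]=E\big[(X_{k-1}+\lambda\dot X_{k-1})\,(L_kb)(X_{k-1})\big].$$
Iterate this identity down to $\dot X_0=0$. By (5), the resulting sum converges to (3).

**Step 5: proof of (iii).** Let $e$ be an edge with a tree neighbourhood. Let $B_e$ be the set of vertices within distance $r-1$ of $e$. Given $G$ and the labels outside $B_e$, the labels in $B_e$ follow the tree posterior tilted by $\exp(-d\lambda M^2/2n)$. Without the tilt, the mean of $g(\sigma_e)$ is exactly the term of $U_{r,1}$ that belongs to $e$.

The logarithm of the tilt varies by at most $C|B_e|(|M|+|B_e|)/n$. A first-order expansion shows that the tilt changes the mean by $-d\lambda c_eM/n$, with an error of at most $C|B_e|^4(1+M^2/n)/n$. Here $c_e$ is the covariance of $g(\sigma_e)$ and $\sum_{v\in B_e}\sigma_v$ under the tree posterior.

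The errors sum to $O(1)$. The variable $c_e$ is local and changes sign when all labels are flipped. So $\|\sum_ec_e\|_4=O(\sqrt n)$ by (L2), and $(M/n)\sum_ec_e=O(1)$. The remaining edges and the term $dM^2/2n$ in $S$ also contribute $O(1)$. Taking conditional expectations given $G$ proves (iii). ∎

### A.5 Manufacturing the hints

**The recovery routine.** Set aside each edge of the input with probability $1/\log n$. In the rest, delete loops and merge parallel edges. The result follows the model of Section 2.1, with parameters within $o(1)$ of the original ones.

Run the algorithm of Fact 2 for every supercritical point of a grid of mesh $1/n$ in $(0,\log n]\times(-1,1)$, with a polynomial cap on the running time. One grid point gives a law within $o(1)$ of the true one in total variation. So, with probability tending to one, at least one output $\hat\sigma$ satisfies $|\hat\sigma\cdot\sigma|\ge cn$.

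Centre each output and halve it, obtaining candidates $\tau\in[-1,1]^n$ with sum zero. Keep the candidate that maximizes $|\sum\tau_i\tau_j|$, where the sum runs over the edges set aside. Given the labels and the candidates, this sum has mean $d\lambda(\tau\cdot\sigma)^2/(2n\log n)$. By Bernstein's inequality and a union bound, all these sums are within $O_P(\sqrt n)$ of their means. Hence the selected candidate satisfies $|\tau\cdot\sigma|\ge c'n$ with probability tending to one, uniformly on compact subsets of $\Theta$.

**Comparison with ideal hints.** In the Poisson model, $G_0,H_1,H_2,H_3$ are independent given the labels. The graph $G_0$ has parameter $\theta_\varepsilon=((1-\varepsilon)d,\lambda)$. Given $(\sigma,G_0,\tau)$, the variables $R_v^{(l)}$ are independent, with means
$$\Big(1-e^{-\varepsilon d(1+\lambda\sigma_vM/n)/6}\Big)\frac{\lambda\sigma_v\,\tau\cdot\sigma}{n+\lambda\sigma_vM}=\gamma\sigma_v+O(|M|/n),\qquad\gamma=(1-e^{-\varepsilon d/6})\,\lambda\,\frac{\tau\cdot\sigma}n .$$
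For small $\varepsilon$ we have $|\gamma|\ge c''\varepsilon\ge2\kappa$ with probability tending to one. Therefore $\hat\gamma=|\gamma|+O_P(n^{-1/2})$.

The estimator is unchanged when $Y$ is replaced by $-Y$. For the analysis we may therefore multiply $Y$ by the sign of $\gamma$. Given $(\sigma,G_0,\tau,\hat\gamma)$, the hints are then independent signs with means $\kappa\sigma_v+\beta_v$, where $\max_v|\beta_v|=O_P(n^{-1/2})$. Their likelihood ratio with respect to ideal hints has second moment $\prod_v(1+\beta_v^2/(1-\kappa^2))$, which is $O_P(1)$.

By the Cauchy–Schwarz inequality, for every $\eta>0$ there is a constant $C=C(\eta,\varepsilon,K)$ with the following property. For large $n$ and every event $\mathcal F$ determined by $(\sigma,G_0,Y)$,
$$P(\mathcal F)\le\eta+C\,P_{\text{ideal}}(\mathcal F)^{1/2}.\tag{13}$$
This constant does not depend on $r$.

### A.6 Proof of the Theorem

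Continuity and positivity of $I$ are part of Proposition 1. We apply both propositions on a compact neighbourhood of $K$ in $\Theta$. It contains $\theta_\varepsilon$ for all $\theta\in K$ and all small $\varepsilon$.

**Approximating the score.** Fix $\eta\in(0,1)$, and choose constants in the following order.

1) By Proposition 2(i), every sufficiently large $r_0$ satisfies $\|U_{r,1}-U_{r_0,1}\|_*<\eta^2$ for all $r\ge r_0$. Fix such an $r_0$, and let $\bar U=U_{r_0,1}(G)$.

2) Choose $\varepsilon$ so small that $|I(\theta_\varepsilon)-I(\theta)|\le\eta$ and $\|\bar U-U_{r_0,1}(G_0)\|_*<\eta^2$. The second requirement can be met because the difference has mean $O(1)$. Moreover, resampling at one vertex affects it only if a held-out edge lies within distance $2r_0+2$ of that vertex. This has probability $O(\varepsilon)$, so the argument for (L2) bounds the norm by $C(r_0)\varepsilon^{1/4}$.

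3) With $C$ from (13), choose $r\ge r_0$ so large that $C\|U_{r,\kappa}-U_{r,1}\|_*<\eta^2$ and $|I_{r,\kappa}-I|\le\eta$.

Let $\hat U=U_r(\lambda)$ be the statistic (4) with the manufactured hints. By (13) and Chebyshev's inequality, for large $n$,
$$P\big(|\hat U-\bar U|>3\eta\sqrt n\big)\le4\eta .\tag{14}$$

Now $\hat U$ depends only on $G$ and on the coin tosses of the algorithm. Let $\bar U'$ be $\bar U$ recomputed from an independent draw of the labels from their posterior given $G$. Then (14) also holds for $\bar U'$. Since $\|\bar U\|_*$ is bounded independently of $r_0$,
$$E\big|\bar U-E[\bar U\mid G]\big|\le E|\bar U-\bar U'|\le C'\sqrt{\eta n},$$
where $C'$ depends only on $K$. With Proposition 2(iii), this gives
$$\lim_{r_0\to\infty}\ \limsup_{n\to\infty}\ \sup_{\theta\in K}\ E|U_{r_0,1}-W|/\sqrt n=0 .\tag{15}$$
It also shows, by (14), that $(\hat U-W)/\sqrt n$ is arbitrarily small in probability when $\eta$ is small.

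**Part (b) in the Poisson model.** Define
$$\Delta_n(\theta)=n^{-1/2}\big(|G|/d-n/2,\ W\big).$$
The required expansion of $\hat d$ is then an identity.

With ideal hints, $\sum_{ij\in G_0}Y_iY_j$ has mean $\frac12(1-\varepsilon)dn\kappa^2\lambda+O(1)$. So (L2) gives $\tilde\lambda-\lambda=O_P(n^{-1/2})$. Near $\lambda$, $|U_r''|$ is bounded by a sum of local statistics and is $O_P(n)$. Taylor expansion and Proposition 2(ii) give
$$\hat I=I_{r,\kappa}(\theta_\varepsilon)+o_P(1),\qquad\sqrt n(\hat\lambda-\lambda)=\frac{U_r(\lambda)}{\sqrt n\,I_{r,\kappa}(\theta_\varepsilon)}+o_P(1).$$
By (13), both statements also hold for the manufactured hints. We have $|I_{r,\kappa}(\theta_\varepsilon)-I(\theta)|\le2\eta$. Also $I$ is bounded below on $K$, and $W/\sqrt n$ is tight. Taking $\eta$ small proves (b).

**The expansion in (a) in the Poisson model.** Write $\theta$ for $\theta_n$, and put $\theta_u=(d_u,\lambda_u)=\theta+uh/\sqrt n$ for $0\le u\le1$. The log-likelihood ratio equals
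$$n^{-1/2}\int_0^1\Big[h_1\Big(\frac{|G|}{d_u}-\frac n2-\frac{\lambda_uE_{\theta_u}[M^2\mid G]}{2n}\Big)+h_2W(\theta_u)\Big]du .$$
Given the labels, the Poisson means change by a relative amount $O(n^{-1/2})$ along this path. So the likelihood ratios of $(G,\sigma)$ between its points have bounded moments of all orders. In particular, the term with $M^2$ is negligible.

Let $\xi_u=(W(\theta_u)-U_{r,1}(\lambda_u))/\sqrt n$. By Hölder's inequality,
$$E_\theta|\xi_u|\le C\,(E_{\theta_u}|\xi_u|)^{1/2}(E_{\theta_u}\xi_u^2)^{1/4}.$$
By (15) and Proposition 2(i), this tends to zero uniformly in $u$, as $n\to\infty$ and then $r\to\infty$. Furthermore,
$$U_{r,1}(\lambda_u)=U_{r,1}-uh_2\sqrt n\,I_{r,1}+o_P(\sqrt n),\qquad\frac{|G|}{d_u}=\frac{|G|}d-\frac{uh_1\sqrt n}{2d}+o_P(\sqrt n).$$
Integrating over $u$ and letting $r\to\infty$ proves the expansion.

**Return to the original model.** Put $t_{ij}=d(1+\lambda\sigma_i\sigma_j)/n$. On randomly oriented simple graphs, the density of $(G,\sigma)$ in the original model with respect to the Poisson model is
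$$Q_\theta=e^{d(1+\lambda)/2}\prod_{i<j}(1-t_{ij})e^{t_{ij}}\prod_{ij\in G}(1-t_{ij})^{-1}.$$
We have $C^{-1}\le Q_\theta\le Ce^{C|G|/n}$. So an event of Poisson probability $\eta$ has probability at most $C\sqrt\eta$ in the original model. This transfers (b).

In the original model, $Q_\theta$ tends in probability to the continuous function
$$c(\theta)=\exp\big(d(1+\lambda)/2+d^2(1+\lambda^2)/4\big).$$
The ratio of the Poisson marginal likelihood to $p_\theta$ is $E_\theta[1/Q_\theta\mid G]$, which therefore tends to $1/c(\theta)$. The ratios $p_{\theta+h/\sqrt n}/p_\theta$ and their inverses have bounded second moments, as do their complete-data versions. The two laws are thus mutually contiguous. The factors $c$ cancel, and the expansion in (a) transfers.

Finally, $\Delta_n$ is tight, and the likelihood ratios are uniformly integrable with mean one. Every subsequential limit $\Delta$ therefore satisfies $Ee^{h^T\Delta}=e^{h^TJh/2}$ for all $h$. Hence $\Delta\sim N(0,J)$. ∎
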